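\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,tikz-cd}
\usepackage[hmargin=1in,vmargin=1.25in]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sfrak}{\mathfrak S}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\Wcal}{\mathcal W}
\newcommand{\mE}{\mathsf H}
\newcommand{\mV}{\mathsf V}
\newcommand{\xx}{\mathbf x}
\newcommand{\yy}{\mathbf y}
\DeclareMathOperator{\dg}{dg}
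\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Des}{Des}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}

\title[A nonsymmetric $n!$ theorem]{Flagged Procesi bundles and a nonsymmetric $n!$ theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Haiman's $n!$ theorem realizes each modified Macdonald polynomial as the character of a fiber of the Procesi bundle. We prove the corresponding theorem for the modified nonsymmetric Macdonald polynomials $\mathsf H_{\eta|\lambda}$ of Blasiak, Haiman, Morse, Pun and Seelinger. For every $\eta|\lambda$ we construct a module over an Iwahori subalgebra of $\mathfrak{gl}_M[x,y]$, contained in the Schur--Weyl dual of a Garsia--Haiman module, whose bigraded character is $\mathsf H_{\eta|\lambda}$ up to the usual normalization.

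These modules are fibers of vector bundles on parabolic flag Hilbert schemes. Our main geometric result is that, when the isospectral Hilbert scheme is pulled back to such a scheme, every union of components indexed by a Bruhat order ideal is Cohen--Macaulay. We also prove a Borel--Weil theorem which lifts the Weyl symmetrization of $\mathsf H_{\eta|\lambda}$ to modules.
\end{abstract}

\maketitle

\section{Introduction}

In 1993 Garsia and Haiman \cite{GH} proposed to explain Macdonald's positivity conjecture by means of a bigraded $\Sfrak_n$-module $R_\mu$ with Frobenius character $\tilde H_\mu(X;q,t)$. Haiman \cite{Hai} proved their conjecture, now called the $n!$ theorem, by showing that the isospectral Hilbert scheme is Cohen--Macaulay. The modules $R_\mu$ are thereby fibers of a vector bundle on the Hilbert scheme of points in the plane, the Procesi bundle. Haglund, Haiman and Loehr later found combinatorial formulas for $\tilde H_\mu$ \cite{HHL05} and for the nonsymmetric Macdonald polynomials \cite{HHL08}.

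At $t=0$, nonsymmetric Macdonald polynomials are characters of affine Demazure modules, by theorems of Sanderson \cite{San} and Ion \cite{Ion}. With both parameters present they are not positive, and a plethystic modification is needed before they can be characters. Blasiak, Haiman, Morse, Pun and Seelinger \cite{BHMPS} found one. Their modified $r$-nonsymmetric Macdonald polynomials $\mE_{\eta|\lambda}$ are positive sums of flagged LLT polynomials and Weyl symmetrize to modified Macdonald polynomials. They also lead to a nonsymmetric shuffle theorem \cite{BHMPS2}.

The question that motivates \cite{BHMPS} is whether a nonsymmetric theory can match the symmetric one in both combinatorics and representation theory. The evidence offered there for the second half was a conjecture that $\mE_{\eta|\lambda}$ is Demazure atom positive, and Alexandersson \cite{Ale} has since disproved it. This leaves the more basic problem: \emph{is there an $n!$ theorem for $\mE_{\eta|\lambda}$?} We show that there is. We construct modules $\mV_{\eta|\lambda}$ that complete the diagram
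\begin{equation}\label{e:square}
\begin{tikzcd}[column sep=2.4cm,row sep=1cm]
W_{(\eta;\lambda)_+}\arrow[r,"\ch"] & \tilde H_{(\eta;\lambda)_+}\\
\mV_{\eta|\lambda}\arrow[r,"\ch"]\arrow[u,"\text{induction}"] &
\tilde\mE_{\eta|\lambda}\arrow[u,swap,"\text{Weyl sym.}"]
\end{tikzcd}
\end{equation}
Here $W_\mu$ is the Schur--Weyl dual of $R_\mu$, and $\tilde\mE_{\eta|\lambda}$ is $\mE_{\eta|\lambda}$ normalized in the same way as $\tilde H_\mu$. Our results fall into three parts.

\subsection{Flagged Garsia--Haiman modules (\S\ref{s:modules})}
Realize the boxes of the diagram of $(\eta;\lambda)$ as points of a grid in $\CC^2$, and place a copy of $U=\CC^M$ at each one. The tensor product of these copies is filtered by bidegree, with associated graded module $W_{(\eta;\lambda)_+}$. For $i\le r$, replace the factor in the first box of row $i$ by $\CC^i\subseteq U$. We define $\mV_{\eta|\lambda}$ to be the associated graded space of the resulting subspace. Theorem~\ref{thm:main} states that
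\begin{equation}\label{e:main-intro}
\ch\mV_{\eta|\lambda}=\tilde\mE_{\eta|\lambda}
\qquad\text{for all $\eta\in\NN^r$ and all partitions $\lambda$.}
\end{equation}

\subsection{Flagged Procesi bundles (\S\S\ref{s:PFH}--\ref{s:Bruhat})}
The proof takes place on the parabolic flag Hilbert schemes of Carlsson, Gorsky and Mellit \cite{CGM}. Goodberry--Orr \cite{GO} and Bechtloff Weising--Orr \cite{BWO} related the $K$-theory classes of their torus fixed points to partially symmetric Macdonald polynomials. We supply the vector bundles.

The pullback of the isospectral Hilbert scheme to a parabolic flag Hilbert scheme is reducible, and its components carry a Bruhat order. Theorem~\ref{thm:CM} states that the union of the components in any order ideal is Cohen--Macaulay. Hence the pullback of the Procesi bundle has a Bruhat filtration by subbundles. We compute the fibers of its graded pieces by restricting repeatedly to a boundary divisor. The arm and leg factors in the Haglund--Haiman--Loehr formula appear as the weights of the conormal bundle of that divisor.

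\subsection{Weyl symmetrization (\S\ref{s:BW})}
We prove that the vector bundle on the flag variety of $\GL_M$ with fiber $\mV_{\eta|\lambda}^*$ has no higher cohomology, and that its space of sections is $W_{(\eta;\lambda)_+}^*$. This is the left arrow in \eqref{e:square}.

Apart from standard facts, we rely on three earlier results: the combinatorial formula for $\mE_{\eta|\lambda}$ (Proposition~\ref{prop:BHMPS}), Haiman's theorem (Theorem~\ref{thm:Haiman}), and the smoothness of parabolic flag Hilbert schemes (Theorem~\ref{thm:CGM}).

\section{Preliminaries}

We work over $\CC$ and write $[M]=\{1,\ldots,M\}$. The partition obtained by sorting a composition $\mu$ is $\mu_+$. For a partition $\mu$ we set $\mathsf n(\mu)=\sum_i(i-1)\mu_i$.

\subsection{Diagrams and fillings}
The \emph{diagram} of $\mu\in\NN^m$ is $\dg(\mu)=\{(i,j)\mid i\in[m],\ 1\le j\le\mu_i\}$. The box $(i,j)$ lies in row $i$ and column $j$. In the conventions of \cite[\S7.1]{BHMPS} it has content $-j$. The \emph{arm} and \emph{leg} of $u=(i,j)$ are
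\[
a(u)=\mu_i-j,\qquad
l(u)=|\{i'<i\mid j\le\mu_{i'}\le\mu_i\}|+|\{i'>i\mid j\le\mu_{i'}+1\le\mu_i\}|.
\]
An \emph{attacking pair} is a pair $((i,j),(i',j))$ with $i<i'$, or $((i,j),(i',j+1))$ with $i>i'$.

Let $T\colon\dg(\mu)\to[M]$ be a filling. We write $\inv(T)$ for the number of attacking pairs $(u,u')$ with $T(u)<T(u')$, and $\Des(T)$ for the set of boxes $(i,j)$ with $j\ge2$ and $T(i,j)>T(i,j-1)$. Set
\[
\wt(T)=t^{\inv(T)}\prod_{u\in\Des(T)}q^{a(u)+1}t^{-l(u)},\qquad z^T=\prod_u z_{T(u)}.
\]
For a strict composition $\mu=(\mu_1,\ldots,\mu_m)$ and \emph{flag bounds} $1\le b_1\le\cdots\le b_m\le M$, define
\begin{equation}\label{e:Hb}
\tilde H^b_\mu(z_1,\ldots,z_M;q,t)=\sum_{T(i,1)\le b_i\text{ for all }i}\wt(T)\,z^T.
\end{equation}

\subsection{Modified nonsymmetric Macdonald polynomials}\label{ss:H}
Let $\eta\in\NN^r$, let $\lambda$ be a partition, and let $M\ge r$. The \emph{flagged shape} of $\eta|\lambda$ is the following pair $(\mu,b)$. The composition $\mu$ is $(\eta;\lambda)$ with its zeroes deleted. The row coming from $\eta_i$ has flag bound $i$, and the rows coming from $\lambda$ have flag bound $M$. Set
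\[
\tilde\mE_{\eta|\lambda}=t^{\mathsf n(\mu_+)}\,
\mE_{\eta|\lambda}[z_1,\ldots,z_r,\,z_{r+1}+\cdots+z_M;\,q,t^{-1}].
\]
For large $M$ this determines $\mE_{\eta|\lambda}$.

\begin{prop}[{\cite[Theorem 7.6.6(b) and Remark 7.6.8]{BHMPS}}]\label{prop:BHMPS}
If $(\mu,b)$ is the flagged shape of $\eta|\lambda$, then $\tilde\mE_{\eta|\lambda}=\tilde H^b_\mu$.
\end{prop}

In \cite{BHMPS} the fillings with a given descent set are grouped together as the tableaux on a tuple of ribbons. Empty rows can be deleted because they do not affect legs in columns $j\ge2$.

\subsection{Hilbert schemes}
Let $H_n$ be the Hilbert scheme of ideals of codimension $n$ in $\CC[x,y]$. The \emph{isospectral Hilbert scheme} $X_n\subseteq H_n\times\CC^{2n}$ is the reduced scheme of tuples $(I,p_1,\ldots,p_n)$ such that the points $p_k=(x_k,y_k)$ list the support of $\CC[x,y]/I$ with multiplicities. The direct image of $\Ocal_{X_n}$ on $H_n$ is the \emph{Procesi bundle} $P_n$.

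The torus $(\CC^*)^2$ acts on these spaces by scaling $x$ and $y$. The fiber of an equivariant bundle at a fixed point is bigraded, and we record its degrees by giving $x$ weight $q$ and $y$ weight $t$. The fixed points of $H_n$ are the ideals $I_\mu$, for partitions $\mu$ of $n$, spanned by the monomials $x^{j-1}y^{i-1}$ with $(i,j)\notin\dg(\mu)$.

\begin{thm}[\cite{Hai}]\label{thm:Haiman}
The sheaf $P_n$ is locally free of rank $n!$. Its sign component is a line bundle, and multiplication followed by projection on this line bundle is a perfect pairing on $P_n$. The fiber of $P_n$ at $I_\mu$ is the Garsia--Haiman module $R_\mu$, whose Frobenius character is $\tilde H_\mu$.
\end{thm}

The scheme $X_2$ is the blowup of $\CC^2\times\CC^2$ along the diagonal. Locally on $H_2$ we have
\begin{equation}\label{e:P2}
P_2=\Ocal\oplus\Ocal\, e,
\end{equation}
where $e$ is whichever of $x_1-x_2$ and $y_1-y_2$ is an equation for the exceptional divisor.

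\subsection{Reflexive sheaves}
On a normal variety, an isomorphism of reflexive sheaves defined outside a closed subset of codimension at least two extends uniquely. If $\rho\colon X\to F$ is a finite surjection from a normal variety to a smooth one and $E$ is a Weil divisor on $X$, then $\rho_*\Ocal(-E)$ is reflexive. It is locally free at a point if $\Ocal(-E)$ is Cohen--Macaulay at all points above it.

The next lemma adapts to chains of sheaves a local cohomology argument that goes back to Grothendieck \cite{SGA2}.

\begin{lemma}\label{lem:lift}
Let $L$ be a smooth divisor in a smooth variety. Let $\Fcal_0\subseteq\cdots\subseteq\Fcal_M$ be reflexive sheaves with $\Fcal_0=\Fcal_M(-L)$, and set $\Gcal_s=\Fcal_s/\Fcal_{s-1}$. Assume that
\begin{itemize}
\item[(i)] the $\Fcal_s$ are locally free outside a closed subset of $L$ of codimension at least three in $L$;
\item[(ii)] outside a closed subset of codimension at least two in $L$, each $\Gcal_s$ is isomorphic to a vector bundle $\Gcal'_s$ defined on all of $L$.
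\end{itemize}
Then every $\Fcal_s$ is locally free, and the isomorphisms in (ii) extend to $\Gcal_s\cong\Gcal'_s$.
\end{lemma}

\begin{proof}
Each $\Gcal_s$ is an $\Ocal_L$-module. The chain
\begin{equation}\label{e:chain}
\Fcal_s(-L)\subseteq\Fcal_{s+1}(-L)\subseteq\cdots\subseteq\Fcal_M(-L)=\Fcal_0\subseteq\cdots\subseteq\Fcal_s
\end{equation}
filters $\Fcal_s|_L$, with quotients $\Gcal_{s'}(-L)$ for $s'>s$ and $\Gcal_{s'}$ for $s'\le s$. By the depth lemma, $\Gcal_s$ is torsion-free on $L$, and is locally free on $L$ wherever $\Fcal_{s-1}$ and $\Fcal_s$ are locally free. So the isomorphism in (ii) extends to an injection $\Gcal_s\to\Gcal_s'$, which is bijective at such points.

Suppose that the locus where some $\Fcal_s$ is not locally free is nonempty, and localize at the generic point of one of its components. Write $H^i$ for local cohomology at the maximal ideal and $f$ for an equation of $L$. By (i), the local ring of $L$ has dimension at least three. Since $\Gcal'_s/\Gcal_s$ has finite length, we get $H^1(\Gcal_s)=\Gcal'_s/\Gcal_s$ and $H^2(\Gcal_s)=0$.

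Thus every map $H^2(\Fcal_{s-1})\to H^2(\Fcal_s)$ is surjective. Their composite is multiplication by $f$ on $H^2(\Fcal_M)\cong H^2(\Fcal_0)$. This module has finite length by local duality, because $\Fcal_M$ is locally free on the punctured spectrum. By Nakayama's lemma it is zero, and so all the $H^2(\Fcal_s)$ are zero. Reflexivity gives $H^1(\Fcal_s)=0$. It follows that $H^1(\Gcal_s)=0$, that is, $\Gcal_s=\Gcal'_s$. By \eqref{e:chain}, each $\Fcal_s/f\Fcal_s$ is now free over $\Ocal_L$. Hence each $\Fcal_s$ is free, a contradiction.
\end{proof}

\section{Flagged Garsia--Haiman modules}\label{s:modules}

In this section we define the modules and state the character formula. No geometry is needed until its proof.

\subsection{Definition}\label{ss:def}
Let $U=\CC^M$, and let $U_i$ be the span of the first $i$ coordinate vectors. Let $B\subseteq\GL_M$ be the stabilizer of this flag, with Lie algebra $\mathfrak b$. The bigraded space
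\[
S=\bigl(\CC[x_1,y_1,\ldots,x_N,y_N]\otimes U^{\otimes N}\bigr)^{\Sfrak_N}
\]
is a module over $\mathfrak{gl}_M[x,y]$. A matrix $\xi(x,y)$ acts as the sum over $k$ of $\xi(x_k,y_k)$ applied to the $k$-th tensor factor. For $0\ne f\in S$, let $\ini(f)$ be its nonzero bihomogeneous component of greatest bidegree, where we compare $x$-degrees first and $y$-degrees second. For a subspace $K\subseteq S$, let $\ini(K)$ be the span of the $\ini(f)$ for $0\ne f\in K$.

Let $\mu=(\mu_1,\ldots,\mu_m)$ be a strict composition of $N$. Choose distinct numbers $\alpha_1=0,\alpha_2,\alpha_3,\ldots$ and distinct numbers $\beta_1,\ldots,\beta_m$. Place the box $(i,j)$ at the point $(\alpha_j,\beta_i)\in\CC^2$. Evaluation at these $N$ points is a surjection
\[
\ev\colon S\longrightarrow\bigotimes_{u\in\dg(\mu)}U.
\]
For a subspace $E$ of the target, set $\gr E=\ini(\ev^{-1}E)/\ini(\ker\ev)$.

\begin{defn}
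Given flag bounds $b_1\le\cdots\le b_m$, the \emph{flagged Garsia--Haiman module} is
\[
W^b_\mu=\gr\bigotimes_{u\in\dg(\mu)}U(u),\qquad
U(i,j)=\begin{cases}U_{b_i}&\text{if $j=1$},\\ U&\text{if $j>1$}.\end{cases}
\]
We write $W_\mu$ when all $b_i=M$, and $\mV_{\eta|\lambda}$ when $(\mu,b)$ is the flagged shape of $\eta|\lambda$.
\end{defn}

The first column lies on the line $x=0$. Hence $W^b_\mu\subseteq W_\mu$ is stable under $B$ and under the Iwahori subalgebra
\[
\mathfrak I=\mathfrak b[y]\oplus x\,\mathfrak{gl}_M[x,y].
\]
Its character $\ch W^b_\mu$ records weights in $z_1,\ldots,z_M$ and bidegrees in $q,t$.

\subsection{The character formula}

\begin{thm}\label{thm:main}
The module $W_\mu$ is $(R_{\mu_+}\otimes U^{\otimes N})^{\Sfrak_N}$. Its $\mathfrak I$-submodule $W^b_\mu$ is independent of the numbers $\alpha_j$ and $\beta_i$, and
\[
\ch W^b_\mu=\tilde H^b_\mu(z_1,\ldots,z_M;q,t).
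\]
In particular, $\ch\mV_{\eta|\lambda}=\tilde\mE_{\eta|\lambda}$ for all $\eta\in\NN^r$, all partitions $\lambda$, and all $M\ge r$.
\end{thm}

We prove Theorem~\ref{thm:main} in \S\ref{ss:proof-main}.

\begin{example}
Take $\eta=(2)$ and $\lambda=(1)$, and place the three boxes at $(0,0)$, $(1,0)$, $(0,1)$. The factor at the origin is $U_1$. With $Y=z_2+\cdots+z_M$, formula \eqref{e:Hb} gives
\[
\tilde\mE_{(2)|(1)}=z_1^3+(q+t)\,z_1^2\,s_1[Y]+q\,z_1\,s_2[Y]+qt\,z_1\,s_{11}[Y].
\]
A vector of weight $z_1^2z_2$ is a function of the position of the letter $2$, and the flag condition says that it vanishes at the origin. Such functions are spanned by $x$ and $y$, which accounts for the coefficient $q+t$. A vector of weight $z_1z_2^2$ is a function of the position of the letter $1$, and it must be supported at the origin. It is a multiple of $1-x-y$, whose initial form has weight $q$. Note that the order in which we compare degrees matters here.
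\end{example}

\begin{remark}
(i) Without flag bounds, the construction is the Schur--Weyl dual of the orbit degeneration of Garsia and Haiman \cite{GH}, and the first sentence of the theorem is a form of Theorem~\ref{thm:Haiman}. The passage to $\mathfrak{gl}_M[x,y]$-modules follows Feigin and Loktev \cite{FL}. Khoroshkin and Makedonskyi \cite{KM} describe $W_\mu$ as an iterated fusion product.

(ii) By \cite{Ale}, the $B$-module $\mV_{\eta|\lambda}$ cannot always have a filtration by Demazure atom modules. We show in \S\ref{s:BW} that it nevertheless behaves well under induction to $\GL_M$.
\end{remark}

\section{Parabolic flag Hilbert schemes}\label{s:PFH}

\subsection{Two forgetful maps}

\begin{defn}
The \emph{parabolic flag Hilbert scheme} $F_{n,m}$ is the reduced scheme of chains of ideals $I^0\subset I^1\subset\cdots\subset I^m$ such that $I^i\in H_{n+m-i}$ and $xI^m\subseteq I^0$.
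\end{defn}

\begin{thm}[{\cite[\S4]{CGM}}]\label{thm:CGM}
The scheme $F_{n,m}$ is smooth of dimension $2n+m$.
\end{thm}

We have exchanged the roles of $x$ and $y$ in \cite{CGM}. The quotient $I^i/I^{i-1}$ is supported at a point $c_i=(0,\theta_i)$, the $i$-th \emph{marked point}. The $n$ points of $I^m$, taken with multiplicity, are \emph{unmarked}. We have $F_{n,0}=H_n$, and $F_{0,m}=\CC^m$ with coordinates $\theta_i$.

The \emph{corank} of a chain is $\dim\,(I^0:x)/I^m$. Let $F^d_{n,m}$ be the open set where the corank is at most $d$. We use the maps
\[
\delta\colon F_{n,m}\to F_{n,m-1},\qquad \iota\colon F_{n-1,m+1}\to F_{n,m},
\]
which forget the first and the last ideal, respectively. Thus $\delta$ deletes the first marked point and $\iota$ unmarks the last one. These are the maps used in \cite{CGM} to construct the operators $d_\pm$.

\begin{lemma}\label{lem:maps}
(a) The image of $\iota$ is the locus of positive corank. The map $\iota$ embeds $F^0_{n-1,m+1}$ as a smooth divisor $L\subset F^1_{n,m}$, with complement $F^0_{n,m}$.

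(b) The map $\delta$ sends $F^0_{n,m}$ to $F^1_{n,m-1}$, with one-dimensional fibers. The fiber over a point of corank zero is parametrized by $\theta_1$.

(c) The map $\delta^n\colon F^0_{n,m+n}\to F_{n,m}$ is surjective.
\end{lemma}

\begin{proof}
A preimage of a chain under $\iota$ is a one-dimensional submodule of $K=(I^0:x)/I^m$. One exists if and only if $K\ne0$, and its corank is $\dim K-1$. The map $\iota$ is proper, and its scheme-theoretic fiber lies in the projective space of lines in $K$. When $\dim K=1$ this is a reduced point. This proves (a).

Setting $x=0$ maps the $\CC[y]$-module $I^0/xI^m$ onto a nonzero ideal of $\CC[y]$, with kernel $x(I^0:x)/xI^m$. Hence
\[
I^0/xI^m\cong\CC[y]\oplus K.
\]
A preimage of the chain under $\delta$ is a submodule of colength one in this module, and it has corank zero if and only if that submodule is torsion-free. If $K=0$, the choices are the ideals $(y-\theta)$. If $\dim K=1$, they are the complements to $K$, which form an affine line. If $\dim K>1$, there are none. This proves (b). For (c), note that $\dim K\le n$. Choose a submodule of the summand $\CC[y]$ which has colength $n$ in $\CC[y]\oplus K$, and a composition series for the quotient.
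\end{proof}

\subsection{Local structure}\label{ss:local}
Let $X_{n,m}=F_{n,m}\times_{H_n}X_n$, where the map to $H_n$ is given by $I^m$. A point of $X_{n,m}$ includes an ordering $p_1,\ldots,p_n$ of the unmarked points. By Theorems~\ref{thm:Haiman} and~\ref{thm:CGM}, the projection
\[
\rho\colon X_{n,m}\to F_{n,m}
\]
is finite and flat, and $X_{n,m}$ is Cohen--Macaulay.

The \emph{defect} of a point is $n+m$ minus the number of distinct points among $c_1,\ldots,c_m$, $p_1,\ldots,p_n$. A chain of ideals decomposes into chains at the points of its support, and so do all nearby chains. Hence $X_{n,m}$ is analytically locally a product of spaces $X_{n',m'}$, one for each of the distinct points (compare \cite[\S3.3]{Hai}). We call this the \emph{product decomposition}. Defect and corank are additive with respect to it.

\begin{lemma}\label{lem:defect}
(a) The locus of defect at least $d$ has codimension at least $d$.

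(b) The scheme $X_{n,m}$ is irreducible and normal. On the locus of defect at most one, the map $(\xx,\yy,\theta)\colon X_{n,m}\to\CC^{2n+m}$ is the blowup along the disjoint smooth centers $p_j=p_k$ and $p_k=c_i$.
\end{lemma}

\begin{proof}
Call a subset of $F_{n,m}$ a \emph{level set} if it is obtained by prescribing the $y$-coordinates of all the marked and unmarked points. We claim that level sets have dimension at most $n$. We use induction on $n$, and for fixed $n$ induction on $m$. The case $n=0$ is clear. The case $m=0$ holds because the ideals of codimension $k$ supported at a given point form a family of dimension $k-1$ \cite{Bri}.

By Lemma~\ref{lem:maps}(a) and induction on $n$, the part of positive corank in any level set has dimension at most $n-1$. The part of corank zero is mapped by $\delta$ into a level set of $F_{n,m-1}$. By Lemma~\ref{lem:maps}(b), this map is injective over the points of corank zero. It has one-dimensional fibers over the remaining points, which form a set of dimension at most $n-1$. The claim follows. Defect at least $d$ confines the $y$-coordinates to a subset of codimension $d$, so (a) holds.

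Now $X_{2,0}=X_2$ is the blowup along $p_1=p_2$, and $X_{1,1}$ is the blowup of $\CC^3$ along $p_1=c_1$, while $X_{0,2}=\CC^2$. With the product decomposition, this describes the locus of defect at most one. That locus is smooth and irreducible, and its complement has codimension at least two. Serre's criterion completes the proof.
\end{proof}

Let $D_{ik}\subset X_{n,m}$ be the closure of the exceptional divisor over $p_k=c_i$, and let $L_k$ be the strict transform of $x_k=0$. The blowup description gives
\begin{equation}\label{e:div}
\operatorname{div}(x_k)=L_k+\sum_iD_{ik}.
\end{equation}
The group $\Sfrak_n$ acts freely at general points of these divisors. Therefore $\sum_kD_{ik}=\rho^*D_i$ for a divisor $D_i$ on $F_{n,m}$, and $\sum_kL_k=\rho^*L$ over $F^1_{n,m}$.

When we apply $\delta$, we let the remaining marked points keep their indices $2,\ldots,m$. Over the points of $F^0_{n,m}$ of defect at most one, we then have
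\begin{equation}\label{e:pullback}
\delta^*D_{ik}=D_{ik}\quad(i\ge2),\qquad \delta^*L_k=D_{1k}.
\end{equation}
The first identity holds in any corank, because $D_{ik}$ is cut out by $(x_k,y_k-\theta_i)$ on both sides. The second follows from the first and \eqref{e:div}, since $L_k$ does not meet the locus of corank zero.

\begin{lemma}\label{lem:small}
Let $E=\sum e_{ik}D_{ik}$, where $|e_{ij}-e_{ik}|\le1$ for all $i,j,k$. Then $\Ocal(-E)$ is Cohen--Macaulay at every point of $X_{n,m}$ of defect at most two.
\end{lemma}

\begin{proof}
Suppose first that each $c_i$ coincides with at most one $p_k$. Then every $D_{ik}$ through the point agrees locally with the Cartier divisor $\rho^*D_i$, and $\Ocal(-E)$ is invertible.

Otherwise $p_j=p_k=c_i$ for some $i$ and $j\ne k$, and there are no other coincidences. By the product decomposition we may work on $X_{2,1}$. After subtracting a multiple of $\rho^*D_1$, we may assume that $E$ is $0$, $D_{11}$ or $D_{12}$. It suffices to show that $D_{11}$ is smooth, since the ideal of a Cohen--Macaulay divisor in a Cohen--Macaulay variety is Cohen--Macaulay.

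In suitable affine coordinates $(u,v)$ centered at $c_1$, the ideal $I^1$ is generated by $f=(u-u_1)(u-u_2)$ and $g=v+\kappa u+\gamma$. Here $u_1,u_2,\kappa,\gamma,\theta_1$ are coordinates on a chart of $X_2\times\CC$. The ideal $I^0$ is the kernel of a nonzero homomorphism from $I^1$ to the residue field at $c_1$. Such a homomorphism is given by $f\mapsto\xi$, $g\mapsto\xi'$, subject to the Koszul relation. Thus $X_{2,1}$ is locally the hypersurface
\[
\gamma\,\xi=u_1u_2\,\xi'\quad\text{in }\C^5\times\PP^1,
\]
and $D_{11}$ is its smooth subvariety $u_1=\gamma=0$.
\end{proof}

\subsection{Fixed points}
Let $\mu=(\mu_1,\ldots,\mu_m)$ be a strict composition of $n+m$. Define $\zeta_\mu\in F^0_{n,m}$ by taking $I^i$ to be the monomial ideal of the partition $(\mu_1-1,\ldots,\mu_i-1,\mu_{i+1},\ldots,\mu_m)_+$. Put
\[
\mu'=(\mu_2,\ldots,\mu_m),\qquad \widehat\mu=(\mu_2,\ldots,\mu_m,\mu_1-1).
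\]

\begin{lemma}\label{lem:fixed}
If $\mu_1=1$, then $\delta(\zeta_\mu)=\zeta_{\mu'}$. If $\mu_1>1$, then $\delta(\zeta_\mu)=\iota(\zeta_{\widehat\mu})\in L$, and the fiber of $\Ocal(-L)$ at this point has weight $q^{a(u)+1}t^{-l(u)}$, where $u=(1,2)\in\dg(\mu)$.
\end{lemma}

\begin{proof}
Only the weight requires proof. By \eqref{e:pullback}, $\delta^*\Ocal(-L)=\Ocal(-D_1)$. Evaluation at $c_1$ maps the line bundle $\mathcal N$ with fibers $I^1/I^0$ to $\Ocal$. This map vanishes exactly where $c_1$ meets another point. Its image is $(x_1,y_1-\theta_1)$ on $X_{1,1}$ and $(\theta_1-\theta_2)$ on $X_{0,2}$. Hence
\[
\mathcal N\cong\prod_{i\ge2}(\theta_1-\theta_i)\cdot\Ocal(-D_1).
\]
At $\zeta_\mu$, the fiber of $\mathcal N$ is spanned by $x^{\mu_1-1}y^h$, where $h=|\{i\ge2\mid\mu_i\ge\mu_1\}|$. So $\Ocal(-D_1)$ has weight $q^{\mu_1-1}t^{h-(m-1)}$. Finally, $a(u)+1=\mu_1-1$ and $l(u)=m-1-h$.
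\end{proof}

\section{Basement bundles}\label{s:basement}

We now construct a vector bundle that accounts for all fillings with a prescribed first column.

\subsection{Definition and statement}
For a word $\sigma\in[M]^n$, let $\Sfrak_\sigma\subseteq\Sfrak_n$ be its stabilizer. For $w\in[M]^m$, set $\inv(w)=|\{i<i'\mid w_i<w_{i'}\}|$. We think of $\sigma_k$ as a letter attached to $p_k$, and of $w_i$ as a letter attached to $c_i$.

\begin{defn}
The \emph{basement sheaf} for $w\in[M]^m$ and $\sigma\in[M]^n$ is the reflexive sheaf
\[
\Pcal(w,\sigma)=\Bigl(\rho_*\,\Ocal\bigl(-\textstyle\sum_{\sigma_k>w_i}D_{ik}\bigr)\Bigr)^{\Sfrak_\sigma}
\]
on $F_{n,m}$. Up to isomorphism, it is unchanged by rearranging $\sigma$.
\end{defn}

\begin{thm}\label{thm:basement}
(a) The sheaf $\Pcal(w,\sigma)$ is locally free on $F^0_{n,m}$.

(b) The Hilbert series of its fiber at $\zeta_\mu$ is
\[
h_\mu(w,\sigma)=t^{-\inv(w)}\sum_T\wt(T),
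\]
where $T$ runs over the fillings of $\dg(\mu)$ with first column $w$ whose remaining entries are a rearrangement of $\sigma$.
\end{thm}

\begin{remark}
Twisting by divisors attached to the individual points is analogous to the construction of Procesi bundles for wreath products; see \cite{BF}. We do not use that theory.
\end{remark}

\subsection{Proof of local freeness}
We use induction on $n+m$. The case $n=0$ is trivial, and the case $m=0$ follows from Theorem~\ref{thm:Haiman}. Assume $n,m\ge1$, and put $w'=(w_2,\ldots,w_m)$.

We work on $F^1_{n,m-1}$, with marked points $c_2,\ldots,c_m$. We identify the divisor $L$ with $F^0_{n-1,m}$, and call its additional marked point $c_{m+1}$. For $0\le s\le M$, define
\[
\Ical_s=\Ocal\Bigl(-\sum_{i\ge2,\ \sigma_k>w_i}D_{ik}-\sum_{\sigma_k>s}L_k\Bigr),\qquad
\Fcal_s=(\rho_*\Ical_s)^{\Sfrak_\sigma}.
\]
These are reflexive sheaves, with $\Fcal_0\subseteq\cdots\subseteq\Fcal_M$ and $\Fcal_0=\Fcal_M(-L)$. The quotient $\Gcal_s=\Fcal_s/\Fcal_{s-1}$ is zero unless the letter $s$ occurs in $\sigma$. If it does, let $\sigma\setminus s$ be the word with one $s$ removed.

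\begin{lemma}\label{lem:Gs}
If $s$ occurs in $\sigma$, then on the locus of defect at most one in $L$ there is a torus-equivariant isomorphism
\begin{equation}\label{e:Gs}
\Gcal_s\cong\prod_{i\ge2,\ w_i<s}(\theta_i-\theta_{m+1})\cdot\Pcal\bigl((w',s),\,\sigma\setminus s\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Choose $j$ with $\sigma_j=s$. Setting $p_j=c_{m+1}$ identifies $L_j$ with the part of $X_{n-1,m}$ over $L$. Consider a point of $L_j$ of defect at most one. Since its corank is one, there are three possibilities.
\begin{itemize}
\item[(i)] The point $p_j$ is distinct from all other points. Then $x_j$ is a coordinate on one factor of the product decomposition. No other $L_k$ passes through the point, and each $D_{ik}$ through it restricts to $D_{ik}$ on $L_j$.
\item[(ii)] We have $p_j=c_i$. Coordinates on the corresponding factor are $x_j/(y_j-\theta_i)$, $y_j$ and $\theta_i$. The first is an equation for $L_j$, and $D_{ij}$ restricts to the divisor of $\theta_i-\theta_{m+1}$.
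\item[(iii)] We have $p_j=p_k$. The double point is not contained in the line $x=0$, as its corank would then be two. Coordinates on the corresponding factor are $x_j$, $x_k$, $y_j$ and $(y_k-y_j)/(x_k-x_j)$. So $L_k$ meets $L_j$ transversally in $D_{m+1,k}$, and the transposition $(j\ k)$ fixes the intersection pointwise.
\end{itemize}
It follows that the invertible sheaf $\Ical_s$ restricts on $L_j$ to
\begin{equation}\label{e:restricted}
\prod_{i\ge2,\ w_i<s}(\theta_i-\theta_{m+1})\cdot
\Ocal\Bigl(-\sum_{\substack{i\ge2,\ k\ne j\\ \sigma_k>w_i}}D_{ik}-\sum_{\sigma_k>s}D_{m+1,k}\Bigr).
\end{equation}
The sheaf $\Gcal_s$ consists of the $\Sfrak_\sigma$-invariant sections of $\Ical_s$ on $\bigcup_{\sigma_k=s}L_k$. Such a section is determined by its restriction to $L_j$, which is $\Sfrak_{\sigma\setminus s}$-invariant. Conversely, the translates of an invariant section on $L_j$ glue. Indeed, two components of the union meet only as in (iii), where $\Ical_s=\Ocal$ and the two translates agree on the intersection. Taking invariants in \eqref{e:restricted} gives \eqref{e:Gs}.
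\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:basement}(a)]
We verify the hypotheses of Lemma~\ref{lem:lift}. Off $L$ we have $\Fcal_s=\Pcal(w',\sigma)$, which is locally free by induction. By \eqref{e:div}, division by $\prod_{\sigma_k>s}x_k$ identifies $\Ical_s$ with $\Ocal(-\sum e_{ik}D_{ik})$, where
\[
e_{ik}=\mathbf 1_{\sigma_k>w_i}-\mathbf 1_{\sigma_k>s}.
\]
For fixed $i$, these numbers all lie in $\{0,1\}$ or all lie in $\{0,-1\}$. So Lemma~\ref{lem:small} shows that $\rho_*\Ical_s$, and hence its summand $\Fcal_s$, is locally free at all points of defect at most two. The other points of $L$ have codimension at least three in $L$, by Lemma~\ref{lem:defect}(a) for $F_{n-1,m}$. This is hypothesis (i).

The right side of \eqref{e:Gs} is locally free on all of $L$ by induction, so Lemma~\ref{lem:Gs} gives hypothesis (ii). We conclude that every $\Fcal_s$ is locally free and that \eqref{e:Gs} holds on all of $L$.

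By \eqref{e:pullback}, the identity
\begin{equation}\label{e:P=F}
\Pcal(w,\sigma)=\delta^*\Fcal_{w_1}
\end{equation}
holds on the locus of defect at most one in $F^0_{n,m}$. The left side is reflexive and the right side is locally free, so it holds on all of $F^0_{n,m}$.
\end{proof}

\subsection{Fibers at fixed points}

\begin{proof}[Proof of Theorem~\ref{thm:basement}(b)]
Both sides are $1$ when $n=0$. We show that for $n\ge1$ they satisfy the same recurrence. If $\mu_1=1$, then \eqref{e:P=F} and Lemma~\ref{lem:fixed} give
\begin{equation}\label{e:rec1}
h_\mu(w,\sigma)=h_{\mu'}(w',\sigma).
\end{equation}
If $\mu_1>1$, we filter $\Fcal_{w_1}|_L$ as in \eqref{e:chain}. Its quotients are vector bundles, so \eqref{e:Gs} and Lemma~\ref{lem:fixed} give
\begin{equation}\label{e:rec2}
h_\mu(w,\sigma)=\sum_s t^{|\{i\ge2\,\mid\, w_i<s\}|}
\bigl(q^{a(u)+1}t^{-l(u)}\bigr)^{\mathbf 1_{s>w_1}}\,
h_{\widehat\mu}\bigl((w',s),\sigma\setminus s\bigr).
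\end{equation}
Here $u=(1,2)$, and $s$ runs over the distinct letters of $\sigma$.

On the combinatorial side, $t^{-\inv(w)}\wt(T)$ is the weight of $T$ with the attacking pairs inside the first column omitted. The box $(1,1)$ belongs to no other attacking pair. If $\mu_1=1$, deleting this box changes no leg in columns $j\ge2$, and we obtain \eqref{e:rec1}.

If $\mu_1>1$, delete $(1,1)$, send $(i,j)$ to $(i-1,j)$ for $i\ge2$, and send $(1,j)$ to $(m,j-1)$. This is a bijection onto $\dg(\widehat\mu)$. By the definitions, it preserves attacking pairs, arms and legs. A filling with $T(u)=s$ becomes a filling with first column $(w',s)$. Two contributions to the weight are lost when $u$ enters the first column. One comes from the attacking pairs $((i,1),u)$ with $i\ge2$ and $w_i<s$. The other comes from the descent at $u$, which is present when $s>w_1$. These are the two factors in \eqref{e:rec2}.
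\end{proof}

\begin{remark}
The bijection above is the rotation of diagrams used in \cite{HHL08}. An algebraic approach to the Haglund--Haiman--Loehr formula through the Carlsson--Mellit algebra is given by Cho and Oh \cite{CO}.
\end{remark}

\section{Flagged Procesi bundles}\label{s:Bruhat}

Throughout this section $N=n+m$ and $F=F_{n,m}$.

\subsection{The Bruhat filtration}
Let $Z=F\times_{H_N}X_N\subseteq F\times\CC^{2N}$, where the map to $H_N$ is given by $I^0$. The direct image of $\Ocal_Z$ on $F$ is the pullback $\Ecal$ of $P_N$. The scheme $Z$ is flat over $F$ and generically reduced, so it is reduced. It has a product decomposition as in \S\ref{ss:local}.

The components $Z_v$ of $Z$ are indexed by the injections $v\colon[m]\to[N]$. On $Z_v$, the point with label $v(i)$ is $c_i$, and the unused labels order the unmarked points. Thus $Z_v\cong X_{n,m}$. The \emph{Bruhat order} on injections is generated by two lowering moves:
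\begin{itemize}
\item replace a value $v(i)$ by a smaller unused label;
\item exchange $v(i)$ and $v(i')$, where $i<i'$ and $v(i)>v(i')$.
\end{itemize}
For a set $\Sigma$ of injections, let $Z_\Sigma$ be the reduced union of the $Z_v$ with $v\in\Sigma$. Let $\Vcal_\Sigma\subseteq\Ecal$ be the sheaf of functions that vanish on all the other components.

\begin{thm}\label{thm:CM}
If $\Sigma$ is a lower order ideal, then $Z_\Sigma$ is Cohen--Macaulay and flat over $F_{n,m}$, and $\Vcal_\Sigma$ is a subbundle of $\Ecal$.
\end{thm}

The three conclusions are equivalent, for any set $\Sigma$. The first two are equivalent because $F$ is smooth. For the third, observe that $\Vcal_\Sigma$ and $\Vcal_{\Sigma^c}$ are orthogonal complements for the pairing of Theorem~\ref{thm:Haiman}, since this is true generically and both subsheaves are saturated. So one is a subbundle if and only if the other is, and $\Ocal_{Z_\Sigma}=\Ecal/\Vcal_{\Sigma^c}$.

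We call $\Sigma$ \emph{flat} if these conditions hold. Flatness is preserved by taking complements and by permuting the labels. Singletons are flat.

\subsection{Proof of the Cohen--Macaulay property}
We first treat points of small defect.

\begin{lemma}\label{lem:flat-small}
Theorem~\ref{thm:CM} holds over the locus of defect at most two.
\end{lemma}

\begin{proof}
Suppose first that $N\le3$. If there are at most three injections, every set is empty, a singleton, or the complement of one of these. Otherwise $N=3$ and $m\in\{2,3\}$. Appending the unused label when $m=2$, we identify the injections with $\Sfrak_3$ in its Bruhat order. Each $Z_v$ is then isomorphic to $F$.

For $\Sigma=\{123,132\}$, the scheme $Z_\Sigma$ is the pullback of $X_2$ by the map $I^1\colon F\to H_2$, so it is flat. For $\Sigma=\{123,213\}$, its coordinate ring is
\begin{equation}\label{e:two}
\Ocal_F[y_1]/\bigl((y_1-\theta_1)(y_1-\theta_2)\bigr),
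\end{equation}
which is free. For $\Sigma=\{123,132,213\}$, the kernel of restriction to $Z_{\{123,132\}}$ is an ideal of $\Ocal_{Z_{213}}=\Ocal_F$. It contains the restriction $\theta_2-\theta_1$ of $y_1-\theta_1$, and by \eqref{e:two} it is contained in $(\theta_2-\theta_1)$. Hence it is invertible and $\Sigma$ is flat. Every other ideal is obtained from one of these, a singleton, or the empty set, by complementing and relabeling as needed.

Now take $N$ arbitrary and a point of $Z$ of defect at most two. The components through this point are indexed by the product of the sets of injections for the factors in the product decomposition. A lowering move in one factor is a lowering move in $Z$, so $\Sigma$ induces an order ideal in this product. If only one factor has more than one point, we are in the case just treated. Otherwise two factors have two points each. An ideal in a product of two chains with at most two elements is either a product of subsets or the complement of a singleton. Both kinds are flat.
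\end{proof}

Next we identify the graded pieces in codimension one. Let $\tau\in[M]^N$ be a weakly increasing word, with stabilizer $\Sfrak_\tau$. For an injection $v$, let $w=(\tau_{v(1)},\ldots,\tau_{v(m)})$, and let $\sigma$ list the letters of $\tau$ at the unused labels. The word $w$ determines the orbit $\Sfrak_\tau v$.

\begin{lemma}\label{lem:pieces}
Let $\Sigma'\subset\Sigma$ be $\Sfrak_\tau$-stable order ideals with $\Sigma\setminus\Sigma'=\Sfrak_\tau v$. On the locus of defect at most one, restriction to $Z_v$ gives an isomorphism
\begin{equation}\label{e:pieces}
\Vcal_\Sigma^{\Sfrak_\tau}/\Vcal_{\Sigma'}^{\Sfrak_\tau}\cong
\prod_{i<i',\ w_i<w_{i'}}(\theta_i-\theta_{i'})\cdot\Pcal(w,\sigma).
\end{equation}
\end{lemma}

\begin{proof}
Restriction embeds the left side in the sheaf of $\Sfrak_\sigma$-invariant functions on $Z_v$. We determine its image in an analytic neighborhood of a point of $F$.

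At a point of defect at most one, $Z_v$ meets at most one other component $Z_{v'}$. This happens when $p_k=c_i$ or $c_i=c_{i'}$, and $v'$ is obtained by transposing the labels of the two coincident points. The function $e$ in \eqref{e:P2} takes opposite values on the two components, and on $Z_v$ it is an equation for $D_{ik}$ or for $\theta_i=\theta_{i'}$. So a function on $Z$ is locally a pair of functions that agree on this reduced divisor.

An invariant function $f$ on $Z_v$ determines functions on all components in the orbit of $v$. We ask when these extend to a section of $\Vcal_\Sigma$. There are three cases.
\begin{itemize}
\item The two labels carry the same letter. Then their transposition lies in $\Sfrak_\tau$ and fixes the intersection pointwise, so the two functions glue.
\item The letters differ and $v'<v$. Then $v'\in\Sigma'$, and we may choose any extension to $Z_{v'}$.
\item The letters differ and $v'>v$. Then $v'\notin\Sigma$, so $f$ must vanish on the divisor, and this is sufficient.
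\end{itemize}
Averaging over $\Sfrak_\tau$ makes an extension invariant. The third case occurs for $D_{ik}$ when $\sigma_k>w_i$, and for $\theta_i=\theta_{i'}$ with $i<i'$ when $w_i<w_{i'}$. This gives \eqref{e:pieces}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CM}]
Let $g=\delta^n\colon F'\to F$, where $F'=F^0_{n,m+n}$. Let $j\colon F''\hookrightarrow F'$ be the locus of defect at most two. Its complement has codimension at least three. Hence every vector bundle $\mathcal A$ on $F'$ satisfies
\begin{equation}\label{e:R1}
j_*j^*\mathcal A=\mathcal A,\qquad R^1j_*j^*\mathcal A=0.
\end{equation}
Choose a maximal chain of order ideals $\emptyset=\Sigma_0\subset\Sigma_1\subset\cdots$ which includes $\Sigma$. The map $g$ does not increase the defect. So by Lemma~\ref{lem:flat-small}, the sheaves $\Vcal_i=j^*g^*\Vcal_{\Sigma_i}$ filter $j^*g^*\Ecal$ by subbundles.

Apply Lemma~\ref{lem:pieces} with $M=N$ and $\tau=(1,\ldots,N)$, and use the first identity in \eqref{e:pullback}. On the locus of defect at most one, $\Vcal_i/\Vcal_{i-1}$ is isomorphic to a sheaf $\Pcal((N,\ldots,N,w),\sigma)$. Here the $n$ marked points deleted by $g$ carry the largest letter, and so impose no condition. This sheaf is a vector bundle on $F'$ by Theorem~\ref{thm:basement}(a), and the isomorphism extends to $F''$.

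By \eqref{e:R1} and induction on $i$, we have $R^1j_*\Vcal_i=0$, and the sheaves $j_*\Vcal_i$ filter $g^*\Ecal$ with locally free quotients. In particular, $j^*g^*\Vcal_\Sigma$ extends to a subbundle $\Vcal'$ of $g^*\Ecal$ on all of $F'$.

It remains to descend to $F$. Let $d$ be the rank of $\Vcal_\Sigma$, and consider the map of vector bundles
\[
\phi\colon\det\Vcal_\Sigma\longrightarrow\textstyle\bigwedge^d\Ecal.
\]
On $F''$, the map $g^*\phi$ identifies the line bundle $g^*\det\Vcal_\Sigma$ with $\det\Vcal'$. This identification extends to $F'$, so $g^*\phi$ vanishes nowhere. Since $g$ is surjective by Lemma~\ref{lem:maps}(c), $\phi$ vanishes nowhere. It is therefore the Pl\"ucker vector of a subbundle of $\Ecal$. That subbundle and $\Vcal_\Sigma$ are saturated and agree generically, so they are equal.
\end{proof}

\subsection{Proof of the character formula}\label{ss:proof-main}
Let $\Wcal=(\Ecal\otimes U^{\otimes N})^{\Sfrak_N}$. This vector bundle is a quotient of $S\otimes\Ocal_F$. Its fiber at a point of defect zero is the tensor product of copies of $U$ indexed by the $N$ points.

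\begin{defn}
Given flag bounds $b_1\le\cdots\le b_m$, the \emph{flagged Procesi bundle} $\Wcal^b\subseteq\Wcal$ consists of the sections whose value at every point of defect zero lies in the subspace with factor $U_{b_i}$ at each $c_i$.
\end{defn}

\begin{prop}\label{prop:Wb}
The sheaf $\Wcal^b$ is a subbundle of $\Wcal$ on $F_{n,m}$. Its fiber at $\zeta_\mu$ has character $\tilde H^b_\mu$.
\end{prop}

\begin{proof}
For a weakly increasing word $\tau$, the summand of $\Wcal$ of weight $z_{\tau_1}\cdots z_{\tau_N}$ is $\Ecal^{\Sfrak_\tau}$. The corresponding summand of $\Wcal^b$ is $\Vcal_\Sigma^{\Sfrak_\tau}$, where
\[
\Sigma=\{v\mid\tau_{v(i)}\le b_i\text{ for all }i\}.
\]
This is an order ideal, because $\tau$ and $b$ are weakly increasing. So Theorem~\ref{thm:CM} gives the first assertion.

A lowering move weakly decreases the word $w$ in lexicographic order. Adding the orbits of $\Sigma$ in that order therefore gives a chain of $\Sfrak_\tau$-stable ideals. The quotients on the left of \eqref{e:pieces} are now known to be vector bundles, so \eqref{e:pieces} holds on all of $F$. The fiber of $\Vcal_\Sigma^{\Sfrak_\tau}$ at $\zeta_\mu$ thus has Hilbert series
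\[
\sum_w t^{\inv(w)}h_\mu(w,\sigma),
\]
with one term for each orbit in $\Sigma$. By Theorem~\ref{thm:basement}(b), this is the coefficient of $z_{\tau_1}\cdots z_{\tau_N}$ in \eqref{e:Hb}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\zeta\in F_{N-m,m}$ be the configuration of \S\ref{ss:def}, with marked points $c_i=(0,\beta_i)$. Each ideal in $\zeta$ is the ideal of a set with $\nu_k$ points on the line $y=\beta_k$, for some $\nu\in\NN^m$. If we contract the $x$-coordinates to zero, this ideal tends to
\[
\bigcap_k\,(x^{\nu_k},\,y-\beta_k)=\bigoplus_{j\ge0}\,x^j\prod_{\nu_k>j}(y-\beta_k)\,\CC[y].
\]
If we then contract the $y$-coordinates, it tends to $I_{\nu_+}$. So these two successive limits take $\zeta$ to $\zeta_\mu$.

Let $\mathcal Q$ be a torus-equivariant vector bundle quotient of $S\otimes\Ocal_F$. For a point $\xi\in F$, let $K_\xi\subseteq S$ be the kernel of the map onto the fiber at $\xi$. Rescaling $f\in K_\zeta$ along the two limits shows that $\ini(f)\in K_{\zeta_\mu}$. Both $\ini(K_\zeta)$ and $K_{\zeta_\mu}$ have codimension $\operatorname{rank}\mathcal Q$ in $S$, so they are equal.

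Apply this to $\mathcal Q=\Wcal$, and to $\mathcal Q=\Wcal/\Wcal^b$, which is a vector bundle by Proposition~\ref{prop:Wb}. We find that $W_\mu$ and $W_\mu^b$ are the fibers of $\Wcal$ and $\Wcal^b$ at $\zeta_\mu$. The theorem now follows from Theorem~\ref{thm:Haiman} and Propositions~\ref{prop:Wb} and~\ref{prop:BHMPS}.
\end{proof}

A torus fixed point of $F_{n,r}$ is a partition from which $r$ boxes are removed in turn, no two from the same row. We index it by $\eta|\lambda$, where $\eta_i>0$ is the length of the row that loses the $i$-th box, and $\lambda$ lists the other rows. The argument just given, with only the first $r$ points marked, yields the following.

\begin{cor}
The fiber of the vector bundle $\Wcal^{(1,2,\ldots,r)}$ on $F_{n,r}$ at the fixed point $\eta|\lambda$ is $\mV_{\eta|\lambda}$, and has character $\tilde\mE_{\eta|\lambda}$.
\end{cor}

\section{Weyl symmetrization}\label{s:BW}

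By \cite[Proposition 7.8.3]{BHMPS}, Weyl symmetrization sends $\mE_{\eta|\lambda}$ to the modified Macdonald polynomial indexed by $(\eta;\lambda)_+$. We conclude by proving this at the level of modules.

\subsection{Raising a flag bound}
A $B$-module defines a homogeneous vector bundle on $\GL_M/B$, which we denote by the same symbol. Let $Q_k\supset B$ be the stabilizer of all the $U_i$ with $i\ne k$. On $Q_k/B\cong\PP^1$, the line bundle $(U_{k+1}/U_k)^*$ is $\Ocal(-1)$. The next proposition lifts \cite[Proposition 3.2.1]{BHMPS}, in the case of $\tilde H_\mu^b$.

\begin{prop}\label{prop:Dem}
Suppose that $b_j=k<M$ and that no other flag bound equals $k$. Let $b'$ be obtained by raising $b_j$ to $k+1$. Then
\[
H^0\bigl(Q_k/B,(W^b_\mu)^*\bigr)=(W^{b'}_\mu)^*,\qquad H^1\bigl(Q_k/B,(W^b_\mu)^*\bigr)=0.
\]
\end{prop}

\begin{proof}
Since $W_\mu^{b'}$ is a $Q_k$-module, it suffices to show that $(W^{b'}_\mu/W^b_\mu)^*$ has no cohomology on $Q_k/B$. We prove this for every fiber of the vector bundle $(\Wcal^{b'}/\Wcal^b)^*$.

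These fibers form a family of vector bundles on $\PP^1$, whose cohomology is computed locally on $F$ by a two-term complex of vector bundles. If that complex is exact generically, it fails to be exact precisely on the divisor of its determinant. So it is enough to consider points of defect at most one. There we show that the fiber of $\Wcal^{b'}/\Wcal^b$ is $(U_{k+1}/U_k)\otimes E$ for a $Q_k$-module $E$. Its dual is then a sum of copies of $\Ocal(-1)$.

The fiber of $\Wcal^b$ is a tensor product over the distinct points, and the factors not involving $c_j$ are $Q_k$-modules. If $c_j$ is a simple point, the claim follows at once. Suppose that $c_j$ coincides with a point whose flag bound is $h\ne k$, where $h=M$ for an unmarked point. By \eqref{e:P2}, the corresponding factor of $\Wcal$ is the lattice $S^2U\oplus e\,\bigwedge^2U$ in $U\otimes U$. For $d\le d'$, the subspace $U_d\otimes U_{d'}$ specializes at $e=0$ to
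\[
S^2U_d\oplus(U_d\wedge U_{d'}),
\]
and so does $U_{d'}\otimes U_d$. The quotient in this factor is therefore $(U_{k+1}/U_k)\otimes U_h$ if $h<k$, and $(U_{k+1}/U_k)\otimes(U_{k+1}\oplus U_h/U_{k+1})$ if $h>k$. Both have the required form.
\end{proof}

\subsection{The Borel--Weil theorem}

\begin{thm}
For all $\eta\in\NN^r$, all partitions $\lambda$, and all $M\ge r$,
\[
H^i\bigl(\GL_M/B,\ \mV_{\eta|\lambda}^*\bigr)=
\begin{cases}W_{(\eta;\lambda)_+}^*&\text{if $i=0$},\\ 0&\text{if $i>0$}.\end{cases}
\]
Consequently $\Hom_B(\mV_{\eta|\lambda},E)=\Hom_{\GL_M}(W_{(\eta;\lambda)_+},E)$ for every rational $\GL_M$-module $E$.
\end{thm}

\begin{proof}
By the Leray spectral sequence for $\GL_M/B\to\GL_M/Q_k$, the step in Proposition~\ref{prop:Dem} does not change cohomology on $\GL_M/B$. In the flagged shape of $\eta|\lambda$, the bounds less than $M$ are distinct. Raise the largest of them to $M$ one step at a time, then the next largest, and so on. We end with the $\GL_M$-module $W_{(\eta;\lambda)_+}$, whose associated bundle is trivial. The last assertion is Frobenius reciprocity.
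\end{proof}

\begin{thebibliography}{99}

\bibitem{Ale} P.~Alexandersson, \emph{Counterexamples to flagged LLT and nonsymmetric Macdonald atom positivity}, arXiv:2611.16899.

\bibitem{BWO} M.~Bechtloff Weising and D.~Orr, \emph{Stable-limit partially symmetric Macdonald functions and parabolic flag Hilbert schemes}, arXiv preprint.

\bibitem{BF} R.~Bezrukavnikov and M.~Finkelberg, \emph{Wreath Macdonald polynomials and the categorical McKay correspondence}, Camb. J. Math. \textbf{2} (2014), 163--190.

\bibitem{BHMPS} J.~Blasiak, M.~Haiman, J.~Morse, A.~Pun, and G.~H. Seelinger, \emph{Flagged LLT polynomials, nonsymmetric plethysm, and nonsymmetric Macdonald polynomials}, arXiv preprint, June 2025.

\bibitem{BHMPS2} J.~Blasiak, M.~Haiman, J.~Morse, A.~Pun, and G.~H. Seelinger, \emph{The nonsymmetric shuffle theorem}, arXiv:2509.24040.

\bibitem{Bri} J.~Brian\c{c}on, \emph{Description de $\mathrm{Hilb}^n\,\mathbb C\{x,y\}$}, Invent. Math. \textbf{41} (1977), 45--89.

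\bibitem{CGM} E.~Carlsson, E.~Gorsky, and A.~Mellit, \emph{The $\mathbb A_{q,t}$ algebra and parabolic flag Hilbert schemes}, Math. Ann. \textbf{376} (2020), 1303--1336.

\bibitem{CO} Y.~Cho and J.~Oh, \emph{Haglund--Haiman--Loehr formula via Carlsson--Mellit algebra}, arXiv:2609.03840.

\bibitem{FL} B.~Feigin and S.~Loktev, \emph{Multi-dimensional Weyl modules and symmetric functions}, Comm. Math. Phys. \textbf{251} (2004), 427--445.

\bibitem{GH} A.~M. Garsia and M.~Haiman, \emph{A graded representation model for Macdonald's polynomials}, Proc. Nat. Acad. Sci. U.S.A. \textbf{90} (1993), 3607--3610.

\bibitem{GO} B.~Goodberry and D.~Orr, \emph{A geometric realization of partially-symmetric Macdonald polynomials}, arXiv preprint.

\bibitem{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.

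\bibitem{HHL05} J.~Haglund, M.~Haiman, and N.~Loehr, \emph{A combinatorial formula for Macdonald polynomials}, J. Amer. Math. Soc. \textbf{18} (2005), 735--761.

\bibitem{HHL08} J.~Haglund, M.~Haiman, and N.~Loehr, \emph{A combinatorial formula for nonsymmetric Macdonald polynomials}, Amer. J. Math. \textbf{130} (2008), 359--383.

\bibitem{Hai} M.~Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. \textbf{14} (2001), 941--1006.

\bibitem{Ion} B.~Ion, \emph{Nonsymmetric Macdonald polynomials and Demazure characters}, Duke Math. J. \textbf{116} (2003), 299--318.

\bibitem{KM} A.~Khoroshkin and I.~Makedonskyi, \emph{On fusion product and $N!/k$-conjecture}, arXiv:2610.07461.

\bibitem{San} Y.~Sanderson, \emph{On the connection between Macdonald polynomials and Demazure characters}, J. Algebraic Combin. \textbf{11} (2000), 269--275.

\end{thebibliography}

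\end{document}
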